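\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newtheorem{theoremmain}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Singularities of the Prandtl system on the axis]{Classification of the singularities of the two dimensional unsteady Prandtl system on the axis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Prandtl's equations, blow-up, self-similarity, classification, genericity, analyticity}

\begin{abstract}
For solutions of the unsteady Prandtl system that are odd in the tangential variable, the tangential derivative on the symmetry axis obeys a nonlocal parabolic equation. Collot, Ghoul, Ibrahim and Masmoudi found an open set of data for which it blows up with a cosine profile. We describe all its blow-up solutions, for every smooth outer flow and with no assumption on the sign, size or shape of the data. Each one is asymptotically a finite stack of explicit self-similar plateaus. Every such stack occurs, and a single cosine plateau occurs for an open and dense set of blow-up data. We also prove that the exponent in their lower bound $(T-t)^{7/4}$ for the radius of analyticity is optimal.
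\end{abstract}

\maketitle

\section{Introduction}

This paper is about the finite time breakdown of the Prandtl system
\begin{equation}\label{prandtl}
\left\{\begin{array}{l}
u_t-u_{yy}+uu_x+vu_y=-p^E_x,\qquad u_x+v_y=0,\qquad x\in\R,\ y>0,\\
u|_{y=0}=v|_{y=0}=0,\qquad u|_{y\to\infty}=u^E,
\end{array}\right.
\end{equation}
where $u^E_t+u^Eu^E_x=-p^E_x$. If $u$ and $u^E$ are odd in $x$, then $\xi(t,y)=-u_x(t,0,y)$ satisfies
\begin{equation}\label{axis}
\left\{\begin{array}{l}
\xi_t-\xi_{yy}+V\xi_y=\xi^2+P(t),\qquad V=\int_0^y\xi,\\
\xi(t,0)=0,\qquad \xi(t,\infty)=\xi^E(t),\qquad \xi(0,\cdot)=\xi_0,
\end{array}\right.
\end{equation}
with $\xi^E=-u^E_x(t,0)$ and $P=p^E_{xx}(t,0)=(\xi^E)'-(\xi^E)^2$. Throughout, $\xi^E\in C^\infty([0,\infty))$ is arbitrary.

\subsection{Earlier work on singularity formation}

Van Dommelen and Shen \cite{VS} detected a singularity of \eqref{prandtl} numerically, using Lagrangian variables. The asymptotic theory of unsteady separation \cite{VC} rests on the hypothesis that the solution stays regular in these variables. For the inviscid system, Collot, Ghoul and Masmoudi \cite{CGM} made this picture rigorous and identified the generic singularity.

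For \eqref{axis}, blow-up was proved by E and Engquist \cite{EE} when $\xi^E=0$, and by Kukavica, Vicol and Wang \cite{KVW} for nontrivial outer flows. These proofs do not describe the singularity. The work closest to ours is that of Collot, Ghoul, Ibrahim and Masmoudi \cite{CGIM}. For $\xi^E=0$ and data in a small $L^1$ neighbourhood of a large cosine bump, they show that $\xi$ forms a plateau of height $(T-t)^{-1}$ and length of order $(T-t)^{-1/2}$, with a $\cos^2$ profile. They also list flatter profiles $G_k$, $k\ge2$, and state as an open problem whether these occur; a sketch is given in the first arXiv version of their paper. The profiles go back to Galaktionov and V\'azquez \cite{GV}, who obtained the cosine behaviour for a special class of solutions of a related free boundary problem. We know of no description of the blow-up of \eqref{axis} for general data.

Our model is the theory of the one dimensional semilinear heat equation. There the blow-up set is finite \cite{CM}, the possible profiles are classified \cite{HV1}, flat ones exist \cite{BK}, and the simplest one is generic \cite{HV2}.

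\subsection{First results: all the blow-up solutions on the axis}

Equation \eqref{axis} is locally well posed in $\cX=\xi^E(0)+L^1(0,\infty)$, see Proposition \ref{pr:cauchy}. Let $T$ be the maximal time of existence, and let $\cB\subset\cX$ be the set of data with $T<\infty$. We write $\tau=T-t$. For an integer $k\ge1$ define
\begin{equation}\label{Gk}
Z_k(\sigma)=\int_0^\sigma\frac{d\sigma'}{1+\sigma'^{2k}},\qquad
L_k=Z_k(\infty)=\frac{\pi}{2k\sin(\pi/2k)},\qquad
G_k(Z_k(\sigma))=\frac1{1+\sigma^{2k}},
\end{equation}
and set $G_k(Z)=0$ for $|Z|\ge L_k$. For $k\geq2$ these are the profiles of \cite{CGIM}. For $k=1$ we have $G_1(Z)=\cos^2Z$ on $[-\pi/2,\pi/2]$, which is their $G_1(2Z)$.

\begin{theoremmain}[Classification]\label{th:class}
Let $\xi_0\in\cB$. There exist $m\ge1$, integers $k_1,\dots,k_m\ge1$ and numbers $\mu_1,\dots,\mu_m>0$ such that the following holds, with $\ell_j(t)=\mu_j\tau^{-1+\frac1{2k_j}}$ and $\bar k=\max_jk_j$.
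\begin{itemize}
\item[(i)] \emph{Profile.} As $t\uparrow T$ we have $\sup_y\xi=\tau^{-1}+O(\tau)$ and
\begin{equation}\label{expansion}
\xi(t,y)=\frac1\tau\sum_{j=1}^mG_{k_j}\Big(\frac{y-y_j(t)}{\ell_j(t)}\Big)+\tilde\xi(t,y),\qquad
\|\tilde\xi(t)\|_{L^\infty}\le C\tau^{-1+\frac1{2\bar k}},
\end{equation}
where
\begin{equation}\label{centres}
y_j(t)=2\sum_{i<j}L_{k_i}\ell_i(t)+L_{k_j}\ell_j(t)+O\big(\tau^{-1+\frac1{\bar k}}+|\log\tau|\big).
\end{equation}
\item[(ii)] \emph{Final state.} $\xi(t)$ converges in $C^\infty_{\rm loc}([0,\infty))$ to a function $\xi^*$, and
$$
\xi^*(y)\sim\Big(\frac{(2k_1-1)y}{\mu_1}\Big)^{\frac{2k_1}{2k_1-1}}\qquad\text{as }y\to\infty.
$$
\item[(iii)] \emph{Complexity.} For $t$ close to $T$, $\xi(t)$ has at least $\sum_jk_j$ strict local maxima. If $P\equiv0$, then $\xi_y(t)$ changes sign at least $2\sum_jk_j-1$ times for every $t\in(0,T)$. This also holds at $t=0$ if $\xi_0(0)=0$ and $\xi_0'$ is continuous and vanishes at infinity.
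\end{itemize}
\end{theoremmain}

The list $(k_j,\mu_j)_{1\le j\le m}$ is determined by the solution, and we call it the \emph{pattern}. Let $\cB_1\subset\cB$ be the set of data with $m=k_1=1$.

\begin{theoremmain}[Generic and exceptional patterns]\label{th:generic}\
\begin{itemize}
\item[(i)] $\cB$ is open in $\cX$, and $T$ is locally Lipschitz on $\cB$. The set $\cB_1$ is open and dense in $\cB$.
\item[(ii)] Every finite list $(k_j,\mu_j)_{1\le j\le m}$ is the pattern of some smooth $\xi_0\in\cB$. If $\xi^E\equiv0$, one can take $\xi_0\in C^\infty_c(0,\infty)$ nonnegative.
\end{itemize}
\end{theoremmain}

Three comments are in order.

\smallskip
\noindent\emph{1. Comparison with \cite[Theorem 1]{CGIM}.} For $\xi_0\in\cB_1$, Theorem \ref{th:class} gives the conclusions of that theorem with $\mu_\infty=\mu_1/2$. The remainder improves from $\tau^{-7/8}$ to $\tau^{-1/2}$, and the error on the centre from $\tau^{-1/4}$ to $|\log\tau|$. By (iii), when $\xi^E=0$, every $C^1$ datum with a single bump, vanishing at the wall and with slope tending to zero at infinity, belongs to $\cB_1$ as soon as it blows up. The bump $\lambda_0^2\sin^2(y/2\lambda_0)\mathbf 1_{[0,2\pi\lambda_0]}$ of \cite{CGIM} is of this kind. It blows up for every $\lambda_0\ge2$, by Lemma \ref{lem:rate} and approximation, since its second derivative is at least $-1/2$. Openness of $\cB_1$ then recovers their theorem.

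\smallskip
\noindent\emph{2. Unstable profiles.} The case $m=1$ of Theorem \ref{th:generic}(ii) solves the open problem of \cite{CGIM} recalled above. By Theorem \ref{th:generic}(i), every pattern other than a single $G_1$ is unstable.

\smallskip
\noindent\emph{3. Regularity behind the singularity.} In a suitable variable of Lagrangian type, $1/(\xi+K)$ stays $C^\infty$ up to and including time $T$, for a large constant $K$ (Proposition \ref{pr:smooth}). This is a form of the regularity hypothesis of \cite{VS,VC}, on the axis and with viscosity.

\subsection{A second result: the radius of analyticity}

Let $u^E=p^E=0$. The traces $U_i=\pa_x^{2i+1}u(t,0,y)$, with $U_0=-\xi$, solve a closed triangular system obtained by differentiating \eqref{prandtl}. The equation for $U_i$ is linear when $i\ge1$, so data $U_i(0)\in L^1$ give solutions on all of $[0,T)$. For analytic data and the cosine blow-up, \cite[Theorem 2]{CGIM} gives
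\begin{equation}\label{upper}
\|U_i(t)\|_{L^\infty}\le C^{i}(2i+1)!\,\tau^{-\frac72i-\frac18},\qquad i\ge2,
\end{equation}
hence a radius of analyticity in $x$ of order at least $\tau^{7/4}$. The authors conjecture that this exponent is optimal. For comparison, the corresponding bound for the inviscid primitive equations has exponent $3/2$ \cite{CIQ}.

\begin{theoremmain}[Optimality of $7/4$]\label{th:radius}
Let $\xi^E\equiv0$, let $\xi_0\in\cB_1$ be bounded with $y\xi_0\in L^2$, and let $U_i(0)\in L^1$ for $i\ge1$. The limit
$$
d=\lim_{t\uparrow T}\tau^4\,U_1\big(t,\tfrac\pi2\mu_1\tau^{-1/2}\big)
$$
exists, and it is a nonzero continuous linear form of $U_1(0)\in L^1$. There are a smooth function $\xi^\sharp$ on $\R$, which is not a polynomial, and $y^\sharp(t)=\pi\mu_1\tau^{-1/2}+O(|\log\tau|)$, such that for all $i\ge0$
\begin{equation}\label{top}
\tau^{\frac72i}\,U_i(t,y^\sharp(t)+y)\longrightarrow-\frac{(2i+1)!}{i!}\Big(\frac{5\pi\mu_1d}{32}\Big)^i\pa_y^i\xi^\sharp(y)
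\end{equation}
locally uniformly in $y$. In particular, if $d\neq0$ then $\liminf_{t\uparrow T}\tau^{7i/2}\|U_i(t)\|_{L^\infty}>0$ for every $i$.
\end{theoremmain}

Thus, unless $U_1(0)$ lies in a closed hyperplane, no bound $\|U_i\|_{L^\infty}\le C_i\tau^{-2\gamma i-N}$ with $N$ fixed and $\gamma<7/4$ can replace \eqref{upper}.

All three theorems concern traces on the axis. We do not prove that a two dimensional solution stays smooth away from the axis until time $T$, nor that it ceases to exist for real $|x|\gg\tau^{7/4}$. The description of the full two dimensional singularity remains open.

\subsection{Strategy of the proof and organisation of the paper}

We do not linearise around a profile. In Section \ref{sec:variables} we take $f=1/(\xi+K)$ as unknown and $a=\int_0^yf$ as space variable. This is the trace on the axis of a volume preserving Crocco type transform, similar to the one used in \cite{CGM} for inviscid profiles. Blow-up now means that $f$ touches zero. The equation for $f$ degenerates there, but its derivatives obey maximum principles.

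Section \ref{sec:axis} proves Theorem \ref{th:class}. The starting point is a lower bound on $\xi_{yy}$; maximum principles of this kind were used for related equations in \cite{GV,CO}. We deduce that $f$ is smooth up to time $T$, estimating higher derivatives in the manner of Oleinik \cite{O}. Sturm's theorem then shows that $f(T)$ has finitely many zeros, each of finite order. A zero of order $2k$ produces a plateau $G_k$.

Section \ref{sec:data} shows that $f(T)$ depends on the data in a Lipschitz way and proves Theorem \ref{th:generic}. As in \cite{HV2}, density is obtained by perturbing near time $T$ and then approximating this perturbation from time $0$. Section \ref{sec:2d} extends the change of variables to all orders in $x$ and proves Theorem \ref{th:radius}. The appendix treats the Cauchy problem.

\section{Notation}

We set $\cL=\pa_t+V\pa_y-\pa_y^2$. The space $C^n_b$ consists of functions with $n$ bounded continuous derivatives. A solution is \emph{regular} on $[t_0,T)$ if $\xi-\xi^E\in C([t_0,T),W^{n,1})$ for all $n$. Every solution is regular on $[t_0,T)$ when $t_0>0$. The $y$ derivatives of a regular solution tend to $0$ at infinity, locally uniformly in $t<T$, which justifies our uses of the maximum principle on the half line. Local $L^p$ and Schauder estimates are those of \cite[Chapter IV]{LSU}.

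We use Sturm's theorem in the following form \cite{A}.

\smallskip
\noindent{\bf (S)} \emph{Let $\rho$ be a smooth solution of $\rho_t=\alpha_2\rho_{aa}+\alpha_1\rho_a+\alpha_0\rho$ on $[t_1,t_2]\times[a_-,a_+]$, with smooth coefficients, $\alpha_2>0$ and $\rho(t,a_\pm)\ne0$. The number of zeros of $\rho(t)$ is finite for $t>t_1$ and is nonincreasing. It drops strictly across any time at which $\rho(t)$ has a multiple zero.}

\section{Change of variables and blow-up profiles}\label{sec:variables}

Since $\cL\xi\ge P$, a regular solution satisfies
\begin{equation}\label{lower}
\inf\xi(t)\ge\inf\xi(t_0)-\int_{t_0}^t|P|.
\end{equation}
On a bounded time interval we may thus fix $K$ with $\xi+K\ge1$. Set
$$
f=\frac1{\xi+K}\in(0,1],\qquad a=\int_0^yf\,dy',\qquad\beta=K^2+P .
$$
For $t<T$ the map $y\mapsto a$ is a diffeomorphism of $[0,\infty)$. We regard $f$ as a function of $(t,a)$. Then $f(t,0)=1/K$, $\pa_y=f\pa_a$, and
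\begin{equation}\label{dictionary}
\xi_y=-\frac{f_a}f,\qquad \xi_{yy}=\frac{f_a^2}f-f_{aa}.
\end{equation}

\begin{lemma}
In the variables $(t,a)$ one has $\cL=\pa_t+b\pa_a-f^2\pa_a^2$, where
\begin{equation}\label{drift}
b=-\frac{f_a(t,0)}K+\int_0^a(K-\beta f-2f_a^2)\,da',
\end{equation}
and
\begin{align}
\cL f&=-1+2Kf-\beta f^2-2ff_a^2,\label{eqf}\\
\cL f_a&=-2ff_af_{aa}+(K-\beta f)f_a,\label{eqfa}\\
\cL f_{aa}&=-2ff_{aa}^2-\beta f_a^2.\label{eqfaa}
\end{align}
\end{lemma}

\begin{proof}
We have $\cL f=-f^2(\xi^2+P)-2f_y^2/f$. This is \eqref{eqf}, because $f\xi=1-Kf$. The chain rule gives the stated form of $\cL$ with $b=\cL a$. At the wall $b=-f_y$, and $fb_a=b_y=\cL f+\xi f$, which gives \eqref{drift}. Finally, differentiate \eqref{eqf} twice, using $\pa_a\cL g=\cL g_a+b_ag_a-2ff_ag_{aa}$.
\end{proof}

The profiles can now be anticipated. Where $f$ is small, \eqref{eqf} reduces to $f_t+bf_a\approx-1$. Near a zero of order $2k$ of $f(T)$ we thus expect $f\approx\tau(1+\sigma^{2k})$, where $\sigma$ is a rescaled distance to that zero. Since $\xi\approx1/f$ and $dy=da/f$, this is the parametrisation \eqref{Gk}.

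\section{Classification on the axis}\label{sec:axis}

\subsection{The blow-up rate}

\begin{lemma}\label{lem:rate}
Let $\xi$ be regular on its maximal interval $[t_0,T)$, and let $\bar T>t_0$. Let $\Lambda>0$ satisfy $\Lambda^2\ge2\sup_{[0,\bar T]}|P|+\sup(\xi_{yy}(t_0))_-$, and set $M(t)=\sup_y\xi$.
\begin{itemize}
\item[(i)] $\xi_{yy}+P\ge-\Lambda^2$ for $t<\min(T,\bar T)$.
\item[(ii)] If $M(t)\ge2\Lambda$ and $t+2/M(t)<\bar T$, then $T\le t+2/M(t)$.
\item[(iii)] If $T\le\bar T$, then $M(t)\le\Lambda\coth(\Lambda\tau)$. Moreover $M(t)\ge\Lambda\cot(\Lambda\tau)$ when $\Lambda\tau<\pi/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Differentiating \eqref{axis} gives
\begin{equation}\label{eqyy}
\cL\xi_y=\xi\xi_y,\qquad\cL\xi_{yy}=\xi_y^2,\qquad\xi_{yy}(t,0)=-P(t).
\end{equation}
The maximum principle gives (i). Along a trajectory $\dot y=V(t,y)$ we then have $\dot\xi=\xi^2+\xi_{yy}+P\ge\xi^2-\Lambda^2$. As $\xi$ is finite before time $T$, this yields (ii) and the upper bound in (iii). By the maximum principle again, after time $t$ the function $\xi$ lies below the solution of $\dot m=m^2+\Lambda^2$ with $m(t)=M(t)$. By \eqref{lower} and the blow-up criterion of Proposition \ref{pr:cauchy}, $m$ cannot stay finite on $[t,T]$. This is the lower bound.
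\end{proof}

\subsection{Regularity up to the blow-up time}

Section \ref{sec:data} requires uniform estimates, so we work with families of solutions.

\begin{definition}
Consider a family of solutions, each regular on its own maximal interval $[t_0,T)$. It is \emph{bounded} if there are constants $\bar T$, $K$ and $(A_n)_{n\ge0}$, common to all its members, such that
$$
T\le\bar T,\qquad\xi+K\ge1\ \text{ on }[t_0,T)\times[0,\infty),\qquad\|f(t_0)\|_{C^n_b}\le A_n\ \text{ for all }n.
$$
\end{definition}

A single blow-up solution, restricted to $[T/2,T)$, forms a bounded family for $K$ large. When a bounded family is given, constants depend only on $\bar T$, $K$, $(A_n)$ and $\xi^E$.

\begin{proposition}\label{pr:smooth}
In a bounded family, $\|f(t)\|_{C^n_b}\le C_n$ for all $n$ and all $t\in[t_0,T)$. Consequently $|b|\le C(1+a)$, all derivatives of $f$ in $(t,a)$ are uniformly bounded on bounded sets, and $f$ extends smoothly to $[t_0,T]\times[0,\infty)$.
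\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{A logarithmic bound on $\xi_{yy}$.} There is $\delta_0>0$ such that $f(t_0)\ge1/(2K)$ on $[0,\delta_0]$. Since $a\le y$, the function $\xi(t_0)$ is bounded in every $C^n([0,\delta_0])$. For $a\ge\delta_0$, Taylor's formula and $f(t_0,a\pm\delta_0\sqrt f)\ge0$ give $f_a^2\le Cf$ at time $t_0$. Hence $|\xi_{yy}(t_0)|\le C$ by \eqref{dictionary}, and Lemma \ref{lem:rate} gives
$$
\xi_{yy}\ge-C,\qquad-K\le\xi\le C/\tau.
$$
On $[0,1]$ let $\underline\xi=-A(1-e^{-(K+1)y})$. As $V\ge-K$ there, for $A$ large we have
$$
\cL\underline\xi=-A(K+1)e^{-(K+1)y}(V+K+1)\le P\le\cL\xi,
$$
and $\underline\xi\le\xi$ on the parabolic boundary. Therefore $\xi_y(t,0)\ge-C$, and so $\xi_y\ge-C(1+y)$ everywhere.

Let $h=\tau^{-1/2}$. The inequality $\xi(y\pm h)\ge\xi(y)\pm h\xi_y(y)-Ch^2$ gives $\xi_y\le Ch$ for all $y$, and $\xi_y\ge-Ch$ for $y\ge h$. For $y\le h$ we use $\xi_y\ge-C(1+y)$ instead. Thus $\xi_y^2\le C/\tau$, and \eqref{eqyy} yields
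\begin{equation}\label{log}
|\xi_{yy}|\le C(1+|\log\tau|).
\end{equation}

\textbf{Step 2.} \emph{No blow-up at the wall.} Along a trajectory $\dot y=V$,
$$
|\dot f|=f^2|\xi^2+\xi_{yy}+P|\le C(1+|\log\tau|).
$$
Choose $\tau_1>0$ so that the integral of the right-hand side over $0<\tau<\tau_1$ is at most $1/(4K)$, and let $t_1=\max(t_0,T-\tau_1)$. There is a uniform $\delta_1\in(0,\delta_0]$ such that $|\xi|\le K$ on $[t_0,t_1]\times[0,\delta_1]$. This follows from $\xi_y^2\le C/\tau_1$ if $t_1>t_0$, and from the bound on the data otherwise.

The trajectories issued from $[0,\delta_1]$ at time $t_1$ therefore satisfy $f\ge1/(4K)$ until time $T$. Since $V\ge-Ky$, they cover $[0,e^{-K\bar T}\delta_1]$ at each time. So $\xi$ and $V$ are bounded near the wall on $[t_0,T)$. Local $L^p$ and Schauder estimates for \eqref{axis} then bound all derivatives of $\xi$ in a smaller neighbourhood of the wall. In particular $|\pa_a^nf(t,0)|\le C_n$.

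\textbf{Step 3.} \emph{Maximum principles.} By \eqref{eqfa}, $f_a$ solves a linear equation with bounded potential, so $|f_a|\le C$. We read \eqref{eqfaa} as a linear equation for $f_{aa}$, with a bounded source and with potential
$$
-2ff_{aa}=2f\xi_{yy}-2f_a^2\le C(1+|\log\tau|).
$$
This bound is integrable in time, so $|f_{aa}|\le C$. For $n\ge1$, the function $w=\pa_a^{n+2}f$ solves
$$
\cL w=2nff_aw_a+c_nw+F_n .
$$
By \eqref{drift} and \eqref{eqfaa}, $c_n$ is a polynomial in $\beta,f,f_a,f_{aa}$, and $F_n$ is a polynomial in $\beta$ and the $\pa_a^jf$ with $j\le n+1$. The maximum principle and induction on $n$ give the bounds. Time derivatives are recovered from \eqref{drift} and \eqref{eqf}.
\end{proof}

We write $f^*=f(T,\cdot)\ge0$. Let $\Phi$ be the flow defined by $\pa_t\Phi=b(t,\Phi)$ and $\Phi(T,s)=s$. Set $c_\infty=(K+\sup_{[0,\bar T]}|\xi^E|)^{-1}$, so that $f(t,\infty)\ge c_\infty$ for $t<T$.

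\begin{lemma}\label{lem:flow}
In a bounded family there are $\delta,\tau_0>0$ with the following properties.
\begin{itemize}
\item[(i)] $f\ge1/(2K)$ for $a\le\delta$.
\item[(ii)] For $\tau\le\tau_0$, uniformly in $s\ge\delta/2$,
\begin{equation}\label{representation}
f(t,\Phi(t,s))=(\tau+f^*(s))(1+O(\tau)),\qquad\pa_s\Phi=1+O(\tau).
\end{equation}
\item[(iii)] If $T-t_1\le\tau_0$, $A\ge1$ and $f(t_1,\cdot)\ge c_\infty/2$ on $[A,\infty)$, then $f\ge c_\infty/4$ on $[t_1,T]\times[3A,\infty)$.
\end{itemize}
The zero set of $f^*$ is a nonempty compact subset of $(0,\infty)$.
\end{lemma}

\begin{proof}
Item (i) follows from $|f_a|\le C$. By \eqref{eqf}, along the flow we have $\dot f=-1+Bf$, where $B=ff_{aa}+2K-\beta f-2f_a^2$ is bounded. Also $b_a$ is bounded. Integrating from time $T$ gives (ii). Item (iii) follows from $|\dot f|\le C$ and $|b|\le C(1+a)$. The last assertion follows from (i), (iii) and $\inf f(t)\to0$.
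\end{proof}

\subsection{Finite order of vanishing}

Fix a blow-up solution. Choose $a_->0$ to the left of all the zeros of $f^*$ with $f^*_a(a_-)<0$. Choose $a_+$ to their right with $f^*_a(a_+)>0$. Let $I=[a_-,a_+]$. For $t$ near $T$ we have $f_a(t,a_\pm)\neq0$. By (S) applied to \eqref{eqfa}, there are $t_2<T$ and $N\in\mathbb N$ such that, for all $t\in[t_2,T)$, $f_a(t)$ has exactly $N$ zeros in $I$, all simple. The equation degenerates at time $T$, so the next statement requires an argument.

\begin{proposition}\label{pr:sturm}
Counted with multiplicity, $f^*_a$ has at most $N$ zeros in $I$.
\end{proposition}

\begin{proof}
Otherwise there are distinct interior points $p_i$ of $I$, and integers $n_i\ge1$ with $N<\sum n_i<\infty$, such that $f_a^*$ vanishes to order at least $n_i$ at $p_i$. We shall split these zeros by adding a small solution of the linear equation satisfied by $f_a$, namely
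$$
\rho_t=f^2\rho_{aa}-(b+2ff_a)\rho_a+(K-\beta f)\rho .
$$

\textbf{Step 1.} \emph{Prescribing jets at time $T$.} Modify the coefficients outside $I$ to obtain the heat equation outside a compact set. We keep all derivatives of the coefficients bounded, and the diffusion coefficient positive for $t<T$. For $t_3\in[t_2,T)$ and $\phi\in C_c^\infty(\R)$, let $\rho$ be the bounded solution on $[t_3,T)\times\R$ with $\rho(t_3)=\phi$.

The function $\pa_a^n\rho$ solves an equation of the same form, with a source linear in the lower derivatives. The maximum principle gives $\|\rho(t)\|_{C^n_b}\le C_n\|\phi\|_{C^n_b}$, with $C_n$ independent of $t_3$. Hence $\rho(T)$ exists and
$$
\|\rho(T)-\phi\|_{C^n_b}\le C_n(T-t_3)\|\phi\|_{C^{n+2}_b}.
$$
Let $E\subset C_c^\infty(\R)$ be a finite dimensional space on which $J\phi=(\pa^j\phi(p_i))_{i,\,0\le j\le n_i}$ is an isomorphism. Fix $t_3$ so close to $T$ that $\phi\mapsto J\rho(T)$ is an isomorphism on $E$ too.

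\textbf{Step 2.} \emph{Splitting.} Let $\e>0$ be small. Put $\gamma_i=\pa_a^{n_i}f_a^*(p_i)/n_i!$ if this number is nonzero, and $\gamma_i=\sqrt\e$ otherwise. Choose $\phi_\e\in E$, with solution $\rho_\e$, so that the Taylor polynomial of degree $n_i$ of $(f_a+\rho_\e)(T)$ at $p_i$ is $\gamma_i\prod_{q=1}^{n_i}(a-p_i-q\e)$. Then $\phi_\e\to0$ as $\e\to0$. For $0\le s\le n_i+1$,
$$
(f_a+\rho_\e)(T,p_i+\e s)=\gamma_i\e^{n_i}\Big(\prod_{q=1}^{n_i}(s-q)+O(\sqrt\e)\Big).
$$
So for small $\e$ this function changes sign more than $N$ times in $I$. The same is then true at times $t<T$ close to $T$. However, for small $\e$, the function $f_a+\rho_\e$ has exactly $N$ simple zeros in $I$ at time $t_3$, and it does not vanish on $[t_3,T]\times\{a_\pm\}$. This contradicts (S).
\end{proof}

Since $f^*\ge0$, it follows that $f^*$ has finitely many zeros $a_1<\dots<a_m$, and that
\begin{equation}\label{taylor}
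f^*(s)=\Big(\frac{s-a_j}{\mu_j}\Big)^{2k_j}\big(1+O(|s-a_j|)\big)\qquad\text{near }a_j,
\end{equation}
for some integers $k_j\ge1$ and some $\mu_j>0$.

\subsection{Proof of Theorem \ref{th:class}}

\textbf{Step 1.} \emph{One plateau.} The rate for $\sup\xi$ is Lemma \ref{lem:rate}(iii). Take small disjoint intervals $I_j$ centred at the $a_j$. Let $y(t,s)$ be the height of the point $a=\Phi(t,s)$, so that $\pa_sy=\pa_s\Phi/f$, and put $y_j(t)=y(t,a_j)$.

Fix $j$ and drop the index from $k_j,\mu_j,\ell_j$. Let $\e=\tau^{1/2k}$ and $s=a_j+\mu\e\sigma\in I_j$. By \eqref{representation} and \eqref{taylor},
\begin{equation}\label{local}
\frac\tau f=\frac{1+O(\e(1+|\sigma|))}{1+\sigma^{2k}},\qquad
\frac{dy}\ell=\frac{1+O(\e(1+|\sigma|))}{1+\sigma^{2k}}\,d\sigma .
\end{equation}
Hence $\tau\xi=G_k(Z_k(\sigma))+O(\e)$ and
\begin{equation}\label{localy}
\frac{y-y_j}\ell=Z_k(\sigma)+\begin{cases}O(\e)&\text{if }k\ge2,\\O(\e\log(2+|\sigma|))&\text{if }k=1.\end{cases}
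\end{equation}
We have $G_k'(Z_k(\sigma))=-2k\sigma^{2k-1}/(1+\sigma^{2k})$, so $G_k$ is Lipschitz on $\R$. For $k=1$, the derivative $G_1'$ is Lipschitz as well, and $|G_1'(Z_1(\sigma))|\le C/(1+|\sigma|)$. This absorbs the logarithm. In all cases,
$$
\tau\xi=G_k\Big(\frac{y-y_j}\ell\Big)+O(\e)\qquad\text{for }s\in I_j .
$$

\textbf{Step 2.} \emph{Summation.} At the endpoints of $I_j$ we have $\xi=O(1)$, so $G_k((y-y_j)/\ell)=O(\e)$ there. By monotonicity of $G_k$, the same bound holds outside $I_j$. Outside all the $I_j$, Lemma \ref{lem:flow} gives $\xi=O(1)$. This proves \eqref{expansion}.

By \eqref{localy}, each half of $I_j$ has length $L_k\ell+O(\tau^{-1+1/k}+|\log\tau|)$ in the variable $y$. The gaps between the $I_j$, and the one between the wall and $I_1$, have length $O(1)$. This proves \eqref{centres}.

By \eqref{local}, exactly $m$ components of $\{\tau\xi>1/4\}$ meet $\{\tau\xi>3/4\}$. The $j$-th one has length equivalent to $2Z_{k_j}(3^{1/2k_j})\ell_j$. So the pattern depends only on $\xi$, and not on $K$.

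\textbf{Step 3.} \emph{Final state.} The function $a(t,\cdot)$ solves $a_y=f(t,a)$ with $a(t,0)=0$. It therefore converges in $C^\infty_{\rm loc}$ to the solution of $a_y=f^*(a)$, $a(0)=0$, which increases to $a_1$. Thus $\xi(t)\to\xi^*=1/f^*(a)-K$. As $a\uparrow a_1$,
$$
y\sim\frac{\mu_1^{2k_1}}{2k_1-1}(a_1-a)^{1-2k_1},\qquad\xi^*\sim\mu_1^{2k_1}(a_1-a)^{-2k_1},
$$
which gives (ii).

\textbf{Step 4.} \emph{Counting.} The function $f_a^*$ vanishes to order $2k_j-1$ at $a_j$, and at least once between consecutive $a_j$. Proposition \ref{pr:sturm} gives $N\ge2\sum k_j-1$. For $t\ge t_2$, $f_a(t)$ has $N$ simple zeros in $I$, is negative at $a_-$ and is positive at $a_+$. So $\xi(t)$ has at least $(N+1)/2$ strict local maxima.

If $P\equiv0$, then by \eqref{eqyy} $\xi_y$ solves a linear equation with a homogeneous Neumann condition, and it vanishes at infinity. By the maximum principle, each component of $\{\xi_y\neq0\}$ in a strip $[t',t]\times[0,\infty)$ reaches time $t'$. The number of sign changes of $\xi_y$ is therefore nonincreasing, as in \cite{Ma}. This proves (iii).\qed

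\section{Dependence on the initial datum}\label{sec:data}

\subsection{A linear estimate}

We call a function on $[t_0,T')\times[0,\infty)$ \emph{tame} if it extends smoothly to $t=T'$ and each of its $a$ derivatives is $O(e^{Ca})$ for some $C$, uniformly in $t$.

\begin{lemma}\label{lem:linear}
Let $\xi$ belong to a bounded family, and let $t_0<T'\le T$. Let $c_0,\dots,c_4$ be smooth, with all $a$ derivatives bounded and all $(t,a)$ derivatives bounded on bounded sets. Let $g$ be a smooth solution on $[t_0,T')\times[0,\infty)$ of
\begin{equation}\label{linear}
\cL g=c_0g+c_1g_a+c_2\,g_a(t,0)+c_3\int_0^ac_4g\,da'+F,\qquad g(t,0)=0 .
\end{equation}
Assume that its $a$ derivatives grow at most polynomially in $a$, locally uniformly in $t<T'$.
\begin{itemize}
\item[(i)] If $F=0$, then $\|g(t)\|_{C^n([0,A])}\le C\|g(t_0)\|_{C^{n+2}_b}$ for $t\in[t_0,T')$. The constant depends only on $n$, $A$, the family and the bounds on the $c_i$.
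\item[(ii)] If $F$ is tame, then so is $g$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $n$. In case (i) let $D=\|g(t_0)\|_{C^{n+2}_b}$. In case (ii) let $D$ be a large constant depending on $n$, $F$ and $g(t_0)$.

\textbf{Step 1.} \emph{The wall.} Let $\delta$ be as in Lemma \ref{lem:flow}. Put
$$
S(t)=\sup_{[t_0,t]\times[0,\delta]}|g|,\qquad\Gamma(t)=\sup_{[t_0,t]}|g_a(\cdot,0)|.
$$
For small $\eta>0$ we have $(\cL-c_1\pa_a)(2\eta a-a^2)\ge1/(4K^2)$ on $[0,\eta]$. Comparison on $[t_0,t]\times[0,\eta]$ gives $|g|\le B(2\eta a-a^2)$, with
$$
B=C(S+\Gamma+D)+S/\eta^2+D/\eta .
$$
Thus $\Gamma\le2\eta B$. Fixing $\eta$ small, we get $\Gamma\le C(S+D)$.

The equation is uniformly parabolic on $[0,\delta]$, and its nonlocal terms are now bounded. The $L^p$ estimates show that $g$ and $g_a$ are H\"older continuous near the wall. Each application of the Schauder estimates then gains one derivative. We obtain
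\begin{equation}\label{wall}
\Gamma(t)+\sum_{j\le n}|\pa_a^jg(t,0)|\le C(S(t)+D).
\end{equation}

\textbf{Step 2.} \emph{The half line.} Take $\Lambda\ge1$ with $|b|\le\Lambda(1+a)$, and let
$$
W=\exp\big(\Lambda e^{\Lambda(t-t_0)}(1+a)\big).
$$
Then $\cL W\ge-CW$, $|W_a|\le CW$ and $\int_0^aW\le W$. In case (ii) we enlarge $\Lambda$ so that $|\pa_a^jF|\le DW$ for $j\le n$. Let $N_j(t)$ be the supremum of $\sum_{i\le j}|\pa_a^ig|/W$ over $[t_0,t]\times[0,\infty)$.

For $j\le n$, the function $\cL\pa_a^jg$ is a bounded multiple of $\pa_a^{j+1}g$, plus terms bounded by $CW(N_j+\Gamma+D)$. Also $\pa_a^jg/W\to0$ at infinity. The maximum principle gives
$$
N_j(t)\le CD+C\sup_{[t_0,t]}\sum_{i\le j}|\pa_a^ig(\cdot,0)|+C\int_{t_0}^t(N_j+\Gamma).
$$
For $j=0$ the boundary term vanishes, and $\Gamma\le C(N_0+D)$ by \eqref{wall}. Gronwall's lemma gives $N_0\le CD$. Then \eqref{wall} and Gronwall's lemma give $N_n\le CD$. Time derivatives are recovered from the equation.
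\end{proof}

\begin{corollary}\label{cor:difference}
Let $\xi,\tilde\xi$ be two members of a bounded family with the same $t_0$. Then $g=\tilde f-f$ solves an equation \eqref{linear} with $F=0$ on $[t_0,\min(T,\tilde T))$, with uniform bounds on the $c_i$. If the zeros of $f^*$ and $\tilde f^*$ lie in $[0,A]$, then
$$
|\tilde T-T|+\|\tilde f^*-f^*\|_{C^n([0,A])}\le C\|g(t_0)\|_{C^{n+2}_b}.
$$
\end{corollary}

\begin{proof}
By \eqref{eqf}, $\cL g=c_0g+c_1g_a-(\tilde b-b)\tilde f_a$ for suitable $c_0$ and $c_1$. An integration by parts in \eqref{drift} gives
$$
\tilde b-b=-\frac{g_a(t,0)}K-2(f_a+\tilde f_a)g+\int_0^a(2f_{aa}+2\tilde f_{aa}-\beta)g\,da' .
$$
This proves the first assertion. Suppose $T\le\tilde T$, and let $a_1$ be a zero of $f^*$. Lemma \ref{lem:rate}(iii) gives $c(\tilde T-T)\le\tilde f(T,a_1)=g(T,a_1)$. Moreover $\tilde f^*-f^*=g(T)+O(\tilde T-T)$ in $C^n([0,A])$. We conclude by Lemma \ref{lem:linear}(i).
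\end{proof}

\subsection{Stability}

Given $\xi_0\in\cB$, we now fix
$$
\bar T=T+1,\qquad K=2+\|\xi(T/2)\|_{L^\infty}+\int_0^{\bar T}|P| .
$$
Suppose that a regular solution $\tilde\xi$ is within distance $1$ of $\xi$ in $L^\infty$ at some time in $[T/2,T)$. By \eqref{lower}, it satisfies $\tilde\xi+K\ge1$ from then on, until $\min(\tilde T,\bar T)$.

\begin{proposition}\label{pr:lipschitz}
Let $\xi_0\in\cB$ and $t_0\in[0,T)$. There is a neighbourhood $\mathcal U$ of $\xi(t_0)$ in $\xi^E(t_0)+L^1$ such that all solutions issued from $\mathcal U$ at time $t_0$ blow up. For all $n$ and $A$, the blow-up time $\tilde T$ and the function $\tilde f^*\in C^n([0,A])$ are Lipschitz on $\mathcal U$. If $\mathcal U$ is small enough, all the zeros of $\tilde f^*$ lie in any prescribed neighbourhood of $\{a_1,\dots,a_m\}$.
\end{proposition}

\begin{proof}
Fix $t_1\in(\max(t_0,T/2),T)$. By Proposition \ref{pr:cauchy}, for $\mathcal U$ small the map $\tilde\xi(t_0)\mapsto\tilde\xi(t_1)-\xi^E(t_1)$ is bounded and Lipschitz into every $W^{n,1}$. Hence $\tilde f(t_1)$ is bounded and Lipschitz in every $C^n_b$. Here we use that two coordinates $a(t_1,\cdot)$ differ by at most the $L^1$ distance of the solutions, and that $\pa_a=(K+\xi)\pa_y$. In particular, Lemma \ref{lem:rate} applies with a common $\Lambda$.

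Take $t_2$ close to $T$. If $\mathcal U$ is small, the solutions exist until $t_2$ and $\sup\tilde\xi(t_2)\ge1/(2(T-t_2))$. Lemma \ref{lem:rate}(ii) gives $t_2<\tilde T\le t_2+4(T-t_2)$. So the solutions form a bounded family on $[t_1,\tilde T)$, with constants independent of $t_2$. Take $T-t_2\le\tau_0/4$. Lemma \ref{lem:flow}(iii) at time $t_2$ then gives $\tilde f^*\ge c_\infty/4$ outside a fixed bounded interval, for $\mathcal U$ small. Corollary \ref{cor:difference} now gives the Lipschitz bounds, and these imply the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{th:generic}(i)}

Proposition \ref{pr:lipschitz} with $t_0=0$ shows that $\cB$ is open and that $T$ is locally Lipschitz. If $\xi_0\in\cB_1$, then for nearby data $\tilde f^*$ vanishes only near $a_1$, where $\tilde f^*_{aa}>0$. So $\cB_1$ is open.

For density, we may assume that $\xi_0\in\cB$ is bounded and that $\xi_0-\xi^E(0)$ has compact support. Let $A=a_m+1$. Fix $\phi\in C^\infty_c(0,\infty)$ with
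$$
\phi=-1+(a-a_1)^2\ \text{ near }a_1,\qquad\phi=1\ \text{ near }a_j\ \text{ for }j\ge2 .
$$

\textbf{Step 1.} \emph{A perturbation near time $T$.} For $t_0\in[T/2,T)$ and $0<\e<\e_0(t_0)$, let $\xi^\e$ be the solution issued at time $t_0$ from $f^\e(t_0)=f(t_0)+\e\phi$. The datum $\xi^\e(t_0)$ equals $\xi(t_0)$ near the wall, so $\xi^\e$ is regular. This datum is smooth in $\e$ on compact sets, and for large $y$ it is a translate of $\xi(t_0)$ by an amount that is smooth in $\e$. Therefore
\begin{equation}\label{psi}
\xi^\e(t_0)=\xi(t_0)+\e\psi+o(\e)\quad\text{in }L^1,
\end{equation}
for some $\psi\in L^1$.

By Propositions \ref{pr:smooth} and \ref{pr:lipschitz}, these solutions and the restrictions of $\xi$ to $[t_0,T)$ form a bounded family, with constants independent of $t_0$ and $\e$. By Lemma \ref{lem:linear}(i), $g=f^\e-f$ is $O(\e)$ in $C^4([0,A])$. By \eqref{linear}, $g_t$ is then $O(\e)$ in $C^2([0,A])$. We can thus fix $t_0$ so close to $T$ that
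\begin{equation}\label{almost}
\|f^\e(t)-f(t)-\e\phi\|_{C^2([0,A])}\le\e/4\qquad\text{for }t_0\le t\le\min(T,T^\e).
\end{equation}
Since $f^*(a_1)=0$, $\phi(a_1)=-1$ and $f^\e\ge0$, this forces $T^\e<T$. Also $T-T^\e\le C\e$, by Proposition \ref{pr:lipschitz} and \eqref{psi}.

We claim that $f_{aa}(T^\e,\cdot)\ge-\e/2$ on a fixed small interval $I_1$ around $a_1$, for all small $\e$. This is clear if $k_1=1$. If $k_1\ge2$, then $f^*_{aa}\ge0$ near $a_1$, and $f^*$, $f_a^*$, $f^*_{aaa}$ vanish at $a_1$. By \eqref{eqfaa}, $\pa_tf_{aa}(T,a_1)=0$. The claim follows from the continuity of $\pa_tf_{aa}$ and from $T-T^\e\le C\e$.

Taking $t=T^\e$ in \eqref{almost}, we get, on small fixed intervals $I_j$ around the $a_j$,
\begin{equation}\label{margin}
\pa_a^2(f^\e)^*\ge\tfrac54\e\ \text{ on }I_1,\qquad(f^\e)^*\ge\tfrac34\e\ \text{ on }I_j\ \text{ for }j\ge2 .
\end{equation}

\textbf{Step 2.} \emph{Approximation from time $0$.} Let $C_0$ be the Lipschitz constant of $\tilde f^*\in C^2([0,A])$ given by Proposition \ref{pr:lipschitz} at time $t_0$. Let $\mathcal S$ be the differential at $\xi_0$ of the flow from time $0$ to time $t_0$. By Lemma \ref{lem:dense} with $(p,q)=(2,1)$, there is $\psi_0\in L^1$ with $\|\mathcal S\psi_0-\psi\|_{L^1}\le1/(4C_0)$.

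Let $\tilde\xi$ be the solution with datum $\xi_0+\e\psi_0$. For small $\e$, \eqref{psi} gives $\|\tilde\xi(t_0)-\xi^\e(t_0)\|_{L^1}\le\e/(2C_0)$. Hence $\|\tilde f^*-(f^\e)^*\|_{C^2([0,A])}\le\e/2$, and the zeros of $\tilde f^*$ lie in $\bigcup I_j$. By \eqref{margin}, $\tilde f^*$ is positive on $I_j$ for $j\ge2$, and $\tilde f^*_{aa}>0$ on $I_1$. Being nonnegative, it has exactly one zero, of order two. So $\xi_0+\e\psi_0\in\cB_1$ for all small $\e>0$.\qed

\subsection{Proof of Theorem \ref{th:generic}(ii)}

A smooth positive function $f_0$ defines a datum by $y=\int_0^ada'/f_0$ and $\xi_0=1/f_0-K$. Let $\Pi=1+\int_0^1|P|$, $K=4\Pi+|\xi^E(0)|$ and $a_j=j$. Choose a smooth function $\phi$, with $0\le\phi\le1/(2\Pi)$, such that:
\begin{itemize}
\item $\phi=((a-a_j)/\mu_j)^{2k_j}$ for $|a-a_j|\le2\delta$, with $\delta$ small, and $\phi$ has no other zero;
\item $\phi=1/(K+\xi^E(0))$ for large $a$;
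\item $\phi(0)=1/K$, and the datum defined by $\phi$ near the wall satisfies the compatibility conditions of all orders.
\end{itemize}
The last property can be arranged by Borel's lemma, since these conditions express each even derivative of $\xi_0$ at $0$ in terms of lower ones. If $\xi^E\equiv0$, we take $\phi\le1/K$, with equality near $0$ and with strict inequality for $|a-a_j|\le2\delta$. The data below are then nonnegative and compactly supported in $(0,\infty)$.

Let $\chi_j$ be a cut-off equal to $1$ on $I_j=[a_j-\delta,a_j+\delta]$ and supported in $|a-a_j|\le2\delta$. Let $0<\theta_0\ll\e\ll1$. For $\lambda=(\lambda_{ji})$ with $|\lambda|\le\e$, set
$$
\phi_\lambda=\phi+\sum_{j=1}^m\sum_{i=0}^{2k_j}\lambda_{ji}\,\chi_j\frac{(a-a_j)^i}{i!},\qquad
\theta(\lambda)=\theta_0-\min\phi_\lambda,\qquad
f_{0,\lambda}=\phi_\lambda+\theta(\lambda)\sum_j\chi_j .
$$
Then $\min f_{0,\lambda}=\theta_0$ and $f_{0,\lambda}\le1/\Pi$. Also $f_{0,\lambda}$ is bounded in every $C^n_b$, uniformly in $\lambda$ and $\theta_0$. By \eqref{dictionary}, $\xi_{0}''\ge-C$, so Lemma \ref{lem:rate}(ii) gives $T_\lambda\le C\theta_0\le1$. By \eqref{lower}, $\xi+K\ge1$. These solutions therefore form a bounded family.

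By Proposition \ref{pr:smooth}, $f_\lambda^*=f_{0,\lambda}+O(\theta_0)$ in every $C^n_{\rm loc}$. Together with Lemma \ref{lem:flow}(iii), this shows that $f^*_\lambda>0$ outside $\bigcup I_j$. By Corollary \ref{cor:difference}, the map
$$
\Psi(\lambda)=\big(\pa_a^i(f_\lambda^*-\phi-\theta(\lambda))(a_j)\big)_{1\le j\le m,\ 0\le i\le2k_j}
$$
is continuous. It satisfies $|\Psi(\lambda)-\lambda|\le C\theta_0\le\e$. Brouwer's theorem gives $\lambda$ with $\Psi(\lambda)=0$, and then $|\lambda|\le C\theta_0$. For this $\lambda$, Taylor's formula gives
$$
f^*_\lambda=\theta(\lambda)+\Big(\frac{a-a_j}{\mu_j}\Big)^{2k_j}\big(1+O(\theta_0|a-a_j|)\big)\qquad\text{on }I_j .
$$
Since $\min f_\lambda^*=0$, we must have $\theta(\lambda)=0$. So \eqref{taylor} holds with the prescribed list, and there is no other zero.\qed

\section{Application to the two dimensional Prandtl system}\label{sec:2d}

We prove Theorem \ref{th:radius}. Here $P=0$, and we view $u=\sum U_ix^{2i+1}/(2i+1)!$ as a formal power series solving \eqref{prandtl}. Every identity below holds coefficient by coefficient, and each coefficient involves finitely many $U_i$. For $t\in(0,T)$ all the $U_i$ are in every $W^{n,1}$, by the linear theory in the appendix.

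\subsection{Regularity at all orders}

Let $X=Kx-u=(K+\xi)x+O(x^3)$. Invert this series at fixed $(t,y)$, and extend the coordinate $a$ by
$$
a=\int_0^y\frac{\pa x}{\pa X}(t,X,y')\,dy' .
$$
The change of variables $(x,y)\mapsto(X,a)$ has Jacobian $1$. In the new variables we write
$$
x=\sum_{i\ge0}f_i(t,a)X^{2i+1},\qquad f_0=f .
$$
At the wall $x=X/K$, so $f_i(t,0)=0$ for $i\ge1$. For $t<T$, the $f_i$ and their derivatives grow at most polynomially in $a$. A direct computation gives
\begin{equation}\label{f1}
f_1=\frac16f^4U_1-\frac12f_a\int_0^yf^4U_1\,dy' .
\end{equation}

\begin{lemma}\label{lem:jets}
Each $f_i$ is tame on $[T/2,T)$. Moreover $f_1$ solves an equation \eqref{linear} with $F=0$.
\end{lemma}

\begin{proof}
As the Jacobian is $1$, we have $\pa_y=x_X\pa_a-x_a\pa_X$. Thus $u_y=-\pa_yX=x_a$ and $u_{yy}=x_Xx_{aa}-x_ax_{aX}$. Write $\pa_t+u\pa_x+v\pa_y=\pa_t+Q\pa_X+R\pa_a$. Applying this field to $X$ gives $Q=Ku-u_{yy}$. Incompressibility gives $Q_X+R_a=0$, and $R=0$ at the wall. Applying the field to $x$, we obtain
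\begin{equation}\label{eqx}
x_t+Qx_X-x_a\int_0^aQ_X\,da'=Kx-X,\qquad Q=K(Kx-X)-x_Xx_{aa}+x_ax_{aX}.
\end{equation}
Write $Q=\sum Q_iX^{2i+1}$. Then $Q_0=K^2f-K-ff_{aa}+f_a^2$, and $-\int_0^aQ_0=b+ff_a$ by \eqref{drift}.

Let $i\ge1$, $n=2i+1$ and $g=f_i$. Below, $\equiv$ denotes equality up to terms built from $f_0,\dots,f_{i-1}$ by products, derivatives and primitives in $a$. There are no such terms when $i=1$. We find
\begin{align*}
Q_i&\equiv-fg_{aa}+(n+1)f_ag_a+(K^2-nf_{aa})g,\\
\int_0^aQ_i&\equiv-fg_a+\frac{g_a(t,0)}K+(n+2)f_ag+\int_0^a\big(K^2-(2n+2)f_{aa}\big)g .
\end{align*}
The coefficient of $X^n$ in \eqref{eqx} is
$$
g_t+fQ_i+nQ_0g-nf_a\int_0^aQ_i+(b+ff_a)g_a\equiv Kg .
$$
This has the form \eqref{linear}, and $F$ is tame by induction on $i$. Lemma \ref{lem:linear}(ii) applies.
\end{proof}

\subsection{Proof of Theorem \ref{th:radius}}

\textbf{Step 1.} \emph{Back to Eulerian variables.} Invert at fixed $(t,a)$ to get $X=\sum X_i(t,a)x^{2i+1}$. Then $X_0=1/f$ and $X_1=-f_1/f^4$. The substitution $X=f^{1/2}X'$, $x=f^{3/2}x'$ gives $x'=X'+\sum_{i\ge1}f^{i-1}f_iX'^{2i+1}$. These coefficients are bounded for bounded $a$, so $|X_i|\le C_if^{-3i-1}$ there.

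At fixed $x$ we have $\pa_ay=1/x_X=\pa_xX$. Hence, in the variables $(x,a)$,
\begin{equation}\label{param}
u=Kx-\sum_{i\ge0}X_ix^{2i+1},\qquad y=\sum_{i\ge0}Y_ix^{2i},\qquad Y_i=(2i+1)\int_0^aX_i\,da' .
\end{equation}
By \eqref{local} with $k=1$, we have $|Y_i|\le C_i\tau^{-3i-1/2}$ for bounded $a$. Eliminating $a$ from \eqref{param} at order $x^3$ gives
\begin{equation}\label{U1}
U_1=6\Big(\frac{f_1}{f^4}-\frac{f_a}fY_1\Big).
\end{equation}
By \eqref{centres} and \eqref{localy}, the point $y=\frac\pi2\mu_1\tau^{-1/2}$ corresponds to $\sigma=o(1)$. There $f\sim\tau$ and $f_a=O(\tau+\tau^{1/2}|\sigma|)=o(\tau^{1/2})$. So the limit $d$ exists and
$$
d=6f_1(T,a_1).
$$

\textbf{Step 2.} \emph{The linear form $d$ is not zero.} The function $U_1$ solves \eqref{linearised} with $(p,q)=(4,3)$. For any $t_0\in[0,T)$, $d$ is a continuous linear form of $U_1(t_0)\in L^1$. This follows from parabolic smoothing, \eqref{f1} and Lemma \ref{lem:linear}(i).

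Take $\phi\in C_c^\infty(0,\infty)$ with $\phi(a_1)=1$. For $t_0\ge T/2$, let $U_1(t_0)$ be given by \eqref{U1} with $f_1(t_0)=\phi$. This function lies in every $W^{n,1}$, since $f_a/f=-\xi_y$, and it vanishes near the wall. By Lemmas \ref{lem:jets} and \ref{lem:linear}(i), $\pa_tf_1(t,a_1)$ is bounded independently of $t_0$. Hence $f_1(T,a_1)=1+O(T-t_0)$. For $t_0$ near $T$, $d$ is thus a nonzero form of $U_1(t_0)$. By Lemma \ref{lem:dense}, it is a nonzero form of $U_1(0)$.

\textbf{Step 3.} \emph{Above the plateau.} Fix $\bar a>a_1$ and let $y^\sharp(t)=Y_0(t,\bar a)$. By \eqref{localy}, $y^\sharp=\pi\mu_1\tau^{-1/2}+O(|\log\tau|)$. The map $Y^\sharp(a)=\int_{\bar a}^ada'/f^*$ is a diffeomorphism from $(a_1,\infty)$ onto $\R$. Define $\xi^\sharp$ by
$$
\xi^\sharp(Y^\sharp(a))=\frac1{f^*(a)}-K .
$$
It is unbounded at $-\infty$, and it is bounded at $+\infty$ by Lemma \ref{lem:flow}(iii). So it is not a polynomial, and none of its derivatives vanishes identically.

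On compact subsets of $(a_1,\infty)$, the functions $X_i$ and $Y_i-Y_i(t,\bar a)$ converge in $C^\infty$ as $t\uparrow T$. For $i\ge2$ we have $\tau^{7i/2}Y_i(t,\bar a)=O(\tau^{(i-1)/2})\to0$. For $i=1$, \eqref{local} and dominated convergence give
$$
\tau^{7/2}Y_1(t,\bar a)\longrightarrow-3\mu_1f_1(T,a_1)\int_\R\frac{d\sigma}{(1+\sigma^2)^4}=-\kappa,\qquad\kappa=\frac{5\pi\mu_1d}{32}.
$$
Put $x=\tau^{7/4}\hat x$ and $y=y^\sharp(t)+\hat y$. Coefficient by coefficient in $\hat x$, and in $C^\infty_{\rm loc}(a_1,\infty)$, \eqref{param} gives
$$
\hat y\to Y^\sharp(a)-\kappa\hat x^2,\qquad\tau^{-7/4}u\to-\hat x\,\xi^\sharp(Y^\sharp(a)).
$$
Since $\pa_aY^\sharp>0$, eliminating $a$ is a continuous operation on the coefficients. Therefore
$$
\tau^{-7/4}u\to-\hat x\,\xi^\sharp(\hat y+\kappa\hat x^2).
$$
The coefficient of $\hat x^{2i+1}$ in this limit is \eqref{top}.\qed

\appendix
\section{The Cauchy problem}

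The following result is standard. For $\xi^E=0$, compare \cite[Proposition 4.1]{CGIM}.

\begin{proposition}\label{pr:cauchy}
Each $\xi_0\in\cX$ gives a unique maximal mild solution of \eqref{axis}, with $\xi-\xi^E\in C([0,T),L^1)$ and $\|\xi_y(t)\|_{L^1}=O(t^{-1/2})$ as $t\to0$.
\begin{itemize}
\item[(i)] It is regular on $[t_0,T)$ for $t_0>0$. It is regular on $[0,T)$ if $\xi_0-\xi^E(0)$ lies in every $W^{n,1}$ and the compatibility conditions hold. If $\xi_0(0)=0$ and $\xi_0'$ is continuous and vanishes at infinity, then $\xi_y(t)\to\xi_0'$ uniformly as $t\to0$.
\item[(ii)] If $T<\infty$, then $\limsup_{t\uparrow T}\|\xi(t)\|_{L^\infty}=\infty$.
\item[(iii)] For $0<t_0<T$, there is a neighbourhood of $\xi_0$ on which the map $\xi_0\mapsto\xi(t_0)-\xi^E(t_0)$ is defined and is $C^1$, bounded and Lipschitz into every $W^{n,1}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $E=\exp\int_0^t\xi^E$, $z=y/E$ and $\vartheta=\xi-\xi^E$. Then
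\begin{equation}\label{theta}
\vartheta_t=E^{-2}\vartheta_{zz}-\Big(\int_0^z\vartheta\Big)\vartheta_z+\vartheta^2+2\xi^E\vartheta,\qquad\vartheta(t,0)=-\xi^E .
\end{equation}
Adding $\xi^Ee^{-z}$ removes the boundary value, and a change of time removes $E^{-2}$. The quadratic terms are bounded in $L^1$ by $2\|\vartheta\|_{L^1}\|\vartheta_z\|_{L^1}$. So Duhamel's formula is a contraction for the norm $\sup_t(\|\vartheta\|_{L^1}+t^{1/2}\|\vartheta_z\|_{L^1})$, on a time interval depending only on the $L^1$ norm of the datum. The fixed point is smooth in the datum. Parabolic regularity gives (i) and (iii). If $\xi$ stays bounded, an integration by parts in the transport term shows that $\|\vartheta\|_{L^1}$ grows at most exponentially. This gives (ii).
\end{proof}

For constants $p,q$, the same argument solves in $L^1$, with the same smoothing, the linear problem
\begin{equation}\label{linearised}
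\cL\eta=p\,\xi\eta-q\,\xi_y\int_0^y\eta,\qquad\eta(t,0)=0 .
\end{equation}
The differential of the flow corresponds to $(p,q)=(2,1)$. The function $U_i$ corresponds to $(p,q)=(2i+2,2i+1)$, with a source term depending on $U_1,\dots,U_{i-1}$.

\begin{lemma}\label{lem:dense}
Assume that $\xi_0\in\cX$ is bounded and that $y(\xi_0-\xi^E(0))\in L^2$. For $0<t_0<T$, the solution operator $\eta(0)\mapsto\eta(t_0)$ of \eqref{linearised} has dense range in $L^1$.
\end{lemma}

\begin{proof}
We use the variable $z$. On $[0,t_0]$ the functions $\vartheta$ and $\int_0^z\vartheta$ are bounded. The energy estimate for $\vartheta+\xi^Ee^{-z}$ in \eqref{theta}, with weight $(1+z)^2$, shows that
$$
n(t)=1+\|(1+z)\xi_z(t)\|_{L^2}\in L^2(0,t_0).
$$
The function $\hat\eta=(1+z)\eta$ solves
$$
\hat\eta_t=E^{-2}\hat\eta_{zz}+\alpha_1\hat\eta_z+\alpha_0\hat\eta-q(1+z)\xi_z\int_0^z\frac{\hat\eta}{1+z'}\,dz',
$$
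where $\alpha_0$, $\alpha_1$ and $\pa_z\alpha_1$ are bounded. The last term has norm at most $Cn(t)$ as an operator on $L^2$. So this Dirichlet problem and its adjoint are well posed in $L^2$, and solutions of the adjoint satisfy
$$
\|\varphi_t+E^{-2}\varphi_{zz}\|_{L^2}\le Cn(t)\|\varphi\|_{H^1}.
$$
Suppose that $\varphi(t_0)\in L^2$ is orthogonal to every $\hat\eta(t_0)$ with $\hat\eta(0)\in L^2$. Then $\varphi(0)=0$.

We recall the backward uniqueness theorem \cite{BT}. Let $\varphi\in H^1(t_1,t_2;L^2)\cap L^2(t_1,t_2;H^2\cap H^1_0)$ satisfy $\|\varphi_t-\varphi_{zz}\|_{L^2}\le n(t)\|\varphi\|_{H^1}$ with $n\in L^2$. If $\varphi(t_2)=0$, then $\varphi\equiv0$.

After reversing and reparametrising time, this applies on $[0,t]$ for each $t<t_0$. By continuity, $\varphi(t_0)=0$. The range is thus dense in $L^2((1+z)^2dz)$, and this space embeds continuously and densely into $L^1$.
\end{proof}

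\end{document}
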